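# Optimal-order Gaussian couplings in the uniform norm for sums with an arbitrary dependency graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kasprzak proved a functional central limit theorem for locally dependent random vectors, with rate $\sqrt{\log n/n}$ for smooth test functionals. We prove a coupling bound in the uniform norm, which covers all Lipschitz functionals. For any dependency graph of bounded degree and any $q\ge2$, the $L^q$ error is at most a constant times $(\sum_i E|X_i|^q)^{1/q}$. This order is optimal even for independent summands. For bounded summands the normalized error is $O(n^{-1/2}\log^3n)$. The graph may be unrelated to the time order, and no stationarity or non-degeneracy is assumed. The result also holds for multiparameter processes. Finally, we remove the logarithm from Kasprzak's rate for smooth functionals.

## 1. Introduction

A graph on $[n]$ is a *dependency graph* for $(X_i)_{i\le n}$ if $(X_i)_{i\in A}$ and $(X_i)_{i\in B}$ are independent whenever $A,B$ are disjoint and no edge joins them. Throughout, $D$ is one plus the maximum degree. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_q$ for the $L^q(P)$ norm, and $C$ for absolute constants.

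### 1.1 Previous results

Kasprzak [14, Theorem 3.1], extending Barbour [2], considers centered, locally dependent vectors $X_i\in\mathbb R^d$ and the process
$$Y_n(t)=\Big(\sum_{i\le\lambda_k}X_{ik}J_{ik}(t)\Big)_{k\le d},\qquad t\in[0,1].$$
The càdlàg functions $J_{ik}$ are independent of $(X_i)$. Let $Z$ be Brownian motion with covariance matrix $\Sigma$. His class $M^1$ consists of functionals with bounded first and second Fréchet derivatives and Lipschitz second derivative. For $g\in M^1$ he proves
$$|Eg(Y_n)-Eg(Z)|\le\|g\|_{M^1}(\epsilon_1+\dots+\epsilon_7).\tag{1}$$
Here $\epsilon_1,\epsilon_2,\epsilon_3$ are third-moment terms, and
$$\epsilon_4=\frac12\sum_{k,l}\sum_{i\le\lambda_k\wedge\lambda_l}\Big|\frac{\Sigma_{kl}}{\sqrt{\lambda_k\lambda_l}}-EX_{ik}X_{il}\Big|,\qquad \epsilon_5=\frac12\sum_{k,l}\sum_{i\le\lambda_k}\sum_{j\ne i}|EX_{ik}X_{jl}|,$$
$$\epsilon_6\asymp\Big(\operatorname{tr}\Sigma\sum_k\frac{\log2\lambda_k}{\lambda_k}\Big)^{1/2},\qquad \epsilon_7=\sum_k\sum_{i\le\lambda_k}\|X_{ik}\|_2\,E\sup_t|J_{ik}(t)-1_{[i/\lambda_k,1]}(t)|.$$
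Barbour, Ross and Zheng [3] convert bounds of this type into bounds for non-smooth functionals, at the cost of a power of $n$.

Sharp pathwise couplings are known in the following settings.

* **Independent summands.** Komlós, Major and Tusnády [15] obtain error $O(\log n)$ for i.i.d. real variables with exponential moments. Sakhanenko [21] obtains $L^q$ error $C_q(\sum E|X_i|^q)^{1/q}$ for independent real variables. Vector versions for general $q$ assume identical distributions or conditions on the covariances; see [12].
* **Time series and lattice fields.** Optimal polynomial rates are proved in [4, 13] and, up to logarithms, in [6]. See [8] for an approach by Stein's method. These works require dependence to decay along the time or lattice index, so that blocks can be decoupled.
* **Empirical distribution functions** of i.i.d. uniform points in $[0,1]^r$. The unnormalized error is $O(\log n)$ for $r=1$ [15] and $O(\log^2n)$ for $r=2$ [23]. For $r\ge3$ the best bound I know is $n^{1/2-1/(2r)}$ up to logarithms [17, 19].

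For general dependency graphs, the sharp or nearly sharp Wasserstein bounds I know concern a single sum in fixed dimension [10, 16, 24].

### 1.2 New results

**Theorem 1.** Let $\nu_1,\dots,\nu_n$ be random $\mathbb R^d$-valued measures on $\mathbb R^r$ with a dependency graph. Let $q\ge2$, and suppose that the total variations $V_i=|\nu_i|(\mathbb R^r)$ lie in $L^q$. Put
$$Y(t)=\sum_i\big(\nu_i((-\infty,t])-E\nu_i((-\infty,t])\big),\qquad t\in\mathbb R^r.$$
Then $Y$ can be coupled with a centered Gaussian process $G$ of the same covariance so that
$$\Big\|\sup_t|Y(t)-G(t)|\Big\|_q\le C_r\sqrt d\,D^4q^{r+2}\Big(\sum_iEV_i^q\Big)^{1/q},$$
where $C_r$ depends only on $r$.

Take $\nu_i=X_i\delta_i$ with centered $X_i\in\mathbb R^d$. We obtain jointly Gaussian vectors $(G_i)$, with the same covariance as $(X_i)$, such that
$$\Big\|\max_{k\le n}\Big|\sum_{i\le k}(X_i-G_i)\Big|\Big\|_q\le C\sqrt d\,D^4q^3\Big(\sum_iE|X_i|^q\Big)^{1/q}.\tag{2}$$
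This is Sakhanenko's inequality for arbitrary dependency graphs. If $|X_i|\le1$, the choice $q=2\vee\log n$ gives error $O(\log^3n)$.

**The order in (2) is optimal.** Let the $X_i$ be i.i.d. and symmetric, with $|X_i|=n^{1/q}$ with probability $1/n$ and $|X_i|=1$ otherwise. Then $\sum E|X_i|^q\le2n$ and $E\max|X_i|\ge(1-e^{-1})n^{1/q}$, whereas $E\max|G_i|\le C\sqrt{\log n}$. Every coupling therefore has expected error at least $n^{1/q}/4$ for large $n$.

Taking $\nu_i=\delta_{\xi_i}$, with $\xi_i\in\mathbb R^r$, gives unnormalized error $O(\log^{r+2}n)$ for the empirical distribution function. For $r\ge3$ this improves the bounds quoted above even for i.i.d. data.

In Kasprzak's setting we assume
$$\Sigma_{kl}=0\quad\text{whenever }\lambda_k\ne\lambda_l.\tag{3}$$
This is automatic when the $\lambda_k$ are equal. It is used implicitly in Step 3 of the proof of (1), to identify the discrete Gaussian process with a discretization of $Z$.

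**Corollary 2.** In the setting of (1), assume (3) and let $(X_i)$ have a dependency graph. For every $q\ge2$ there is a coupling with
$$E\sup_t|Y_n(t)-Z(t)|\le C\sqrt d\,D^4q^3\Big(\sum_iE\Big(\sum_k|X_{ik}|\Big)^q\Big)^{1/q}+C\sqrt{d(\epsilon_4+\epsilon_5)}+C\epsilon_6+\epsilon_7.$$

**Proposition 3.** Under the hypotheses of [14, Theorem 3.1] and (3), the bound (1) holds with $\epsilon_6$ replaced by $C\sum_{k,l}|\Sigma_{kl}|\lambda_k^{-1}\log2\lambda_k$.

For example, let $Y_n(t)=n^{-1/2}\sum_{i\le nt}\xi_i$. Suppose the $\xi_i$ are centered and uncorrelated, each has covariance $\Sigma$, and $D,d$ are fixed. Then (1) gives $\sqrt{\log n/n}$ for $g\in M^1$, and our results give the following rates.

| Test functionals | Assumption | Rate |
|---|---|---|
| $M^1$ | bounded third moments | $n^{-1/2}$ |
| all Lipschitz | bounded $q$th moments | $n^{1/q-1/2}$ |
| all Lipschitz | uniformly bounded summands | $n^{-1/2}\log^3n$ |

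Theorem 1 rests on a dimension-free coupling that controls all directions at once.

**Theorem 4.** Let $p\ge3$ be an integer. Let $X_i\in\mathbb R^N$ be centered, with a dependency graph, and suppose $|X_i|\le b$ and $\sum_iE|X_i|^p\le b^p$. Put $W=\sum X_i$. There is a coupling with $G\sim N(0,\operatorname{Cov}W)$ such that, for all unit vectors $u$,
$$\|\langle u,W-G\rangle\|_p\le CD^4\,b\,p\Big(p+\log_+\frac{\|\langle u,W\rangle\|_2}{Db}\Big).$$

For independent summands, Ruan [20] proves an $L^2$ bound of this kind in the eigendirections of the covariance.

**Limitations.** A dependency graph is a stronger assumption than the two-level neighbourhood condition of [14], although it holds in the scan example there. Proposition 3 does not need it. The powers of $D$, $q$ and $\log n$ are not claimed to be optimal. All couplings are for fixed $n$.

**Method and credit.** The coupling is the stochastic localization coupling used in [20]; compare [9]. Hermite estimates for the score follow [5, 10], and cumulant expansions in Stein's method appear in [1, 16]. The dyadic embedding in Section 7 is familiar from discrepancy theory [18]. The main new steps are Lemma 5 and Proposition 7. Lemma 5 bounds cumulants by the true variance, whereas the usual bounds [11] are proportional to the number of summands. Proposition 7 is a self-bounding argument that removes all dependence on the dimension.

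## 2. Conventions and standard facts

For tensors, $|\cdot|$ is the Hilbert–Schmidt norm, and matrices act on the first index. Joint cumulants are denoted by $\kappa$. For $A\subset[n]$, let $\bar A$ be $A$ together with its neighbours.

A ball of radius $m$ has at most $D^m$ vertices. In a graph of degree at most $\Delta$, at most $(e\Delta)^{\ell-1}$ connected sets of size $\ell$ contain a given vertex [7]. For square-integrable $f_i=f_i(X_i)$ we have $E|\sum(f_i-Ef_i)|^2\le D\sum E|f_i|^2$.

We also use two moment bounds, valid for $p\ge2$.

**(R)** If $U_i\ge0$ is a function of $X_i$, then
$$\Big\|\sum U_i\Big\|_p\le CDp\Big(\sum EU_i+\Big(\sum EU_i^p\Big)^{1/p}\Big).$$
To see this, colour the graph with $D$ colours and apply Rosenthal's inequality in each colour class.

**(G)** Let $G$ be a centered $\mathbb R^d$-valued Gaussian process on a finite subset of $\mathbb R^r$. Suppose
$$E|G(t)-G(s)|^2\le\sum_{a=1}^r|F_a(t_a)-F_a(s_a)|,$$
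where each $F_a$ is nonnegative, nondecreasing, and varies by at most $w$ on the index set. Then
$$\Big\|\max_{s,t}|G(t)-G(s)|\Big\|_p\le Cr\sqrt{dpw}.$$
To see this, compare each coordinate with $\sum_aB_a(F_a(t_a))$, for independent Brownian motions $B_a$, by the Sudakov–Fernique inequality. Then apply Gaussian concentration.

## 3. Cumulants are controlled by the true variance

An *additive functional* is a sum $\sum_if_i(X_i)$ with bounded real functions $f_i$. It is *$b$-bounded* if $|f_i|\le b$ for all $i$. Write $\sigma(S)^2=\operatorname{Var}S$.

**Lemma 5.** Let $S,S'$ be additive functionals, and let $H_1,\dots,H_m$ be 1-bounded additive functionals, $m\ge1$. Then
$$|\kappa(S,S',H_1,\dots,H_m)|\le m!\,(CD^4)^m\sigma(S)\sigma(S').$$

*Proof.* Polarization costs a factor of at most $m^m/m!\le e^m$. So we may assume $S=S'=\sum f_i$ and $H_1=\dots=H_m=H=\sum h_i$, where $f_i,h_i$ are functions of $X_i$. Put $\sigma=\sigma(S)$. For $A\subset[n]$, let $\mathcal F_A$ be generated by $(X_i)_{i\in A}$, and set
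$$v_A=\operatorname{Var}(S\mid\mathcal F_A),\qquad\alpha_A=\sigma^2-\operatorname{ess\,inf}v_A\ge0.$$

*Step 1: if $A_1,\dots,A_\ell$ are at mutual distance at least 4, then*
$$\sum_a\alpha_{A_a}\le\sigma^2.\tag{4}$$
Let $A=\bigcup A_a$. We claim that for all $i,j$,
$$\operatorname{Cov}(f_i,f_j\mid\mathcal F_A)-\operatorname{Cov}(f_i,f_j)=\sum_a\big[\operatorname{Cov}(f_i,f_j\mid\mathcal F_{A_a})-\operatorname{Cov}(f_i,f_j)\big].$$
Suppose first that $\{i,j\}$ meets no $\bar A_b$ except possibly $\bar A_a$. Then the variables indexed by $\{i,j\}\cup A_a$ are independent of the other blocks, and the identity follows.

Otherwise $i\in\bar A_a$ and $j\in\bar A_b$ with $a\ne b$. The sets $A_a\cup\{i\}$, $A_b\cup\{j\}$ and the remaining blocks are then disjoint and mutually non-adjacent, so every covariance in the identity vanishes.

Summing over $i,j$ gives
$$0\le v_A=\sigma^2+\sum_a(v_{A_a}-\sigma^2).$$
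The summands are independent, so their essential infima add. This proves (4).

*Step 2: a zero-free region.* We use the standard local-lemma induction; compare [22]. Take complex $\theta_k$ with $|\theta_k|\le\rho=1/(24D)$. Set $z_k=e^{\theta_kh_k}-1$, so that $|z_k|\le1/(12D)$, and put $\mathcal Z(U)=E\prod_{k\in U}(1+z_k)$. We show by induction on $|U|$ that
$$|\mathcal Z(U)|\ge\Big(1-\frac1{2D}\Big)|\mathcal Z(U\setminus\{j\})|,\qquad j\in U.$$
Expand the product and group the terms by the connected component of $j$:
$$\mathcal Z(U)-\mathcal Z(U\setminus\{j\})=\sum_{\substack{j\in T\subset U\\T\text{ connected}}}E\Big[\prod_{k\in T}z_k\Big]\mathcal Z(U\setminus\bar T).$$
Since $(1-\frac1{2D})^D\ge\frac12$, the induction hypothesis gives $|\mathcal Z(U\setminus\bar T)|\le2^{|T|}|\mathcal Z(U\setminus\{j\})|$. The induction closes because
$$\sum_{\ell\ge1}(eD)^{\ell-1}(6D)^{-\ell}\le\frac1{2D}.$$
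In particular, $|\mathcal Z(U)|\ge2^{-|U|}$.

*Step 3: Taylor coefficients.* Define
$$E_\theta[\,\cdot\,]=\frac{E[\,\cdot\,e^{\sum\theta_kh_k}]}{Ee^{\sum\theta_kh_k}},\qquad v(\theta)=E_\theta S^2-(E_\theta S)^2.$$
Then $\kappa(S,S,H,\dots,H)/m!$ is the sum of the Taylor coefficients of $v$ of total degree $m$.

A joint cumulant vanishes when its arguments split into two independent groups. Hence a monomial with support $A$ can contribute only if $A\cup\{i,j\}$ is connected for some $i,j$. In that case $A$ is connected in the graph joining vertices at distance at most 3. Let $\mathcal A$ be the family of sets of size between 1 and $m$ that are connected in this graph.

Fix $A\in\mathcal A$, and let $\theta$ be supported on $A$ with $|\theta_k|\le\rho$. The complex density of $E_\theta$ is $\mathcal F_A$-measurable. By Step 2 its modulus is at most $(2e^\rho)^m\le3^m$. Put $\mu_A=E[S\mid\mathcal F_A]-ES$ and $\beta=\sigma^2-\alpha_A$. Then
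$$v(\theta)-\beta=E_\theta[(v_A-\beta)+\mu_A^2]-(E_\theta\mu_A)^2.$$
Both $v_A-\beta$ and $\mu_A^2$ are nonnegative, and their expectations sum to $\alpha_A$. Therefore $|v(\theta)-\beta|\le2\cdot9^m\alpha_A$.

At most $2^{m-1}$ monomials of degree $m$ have support $A$. Cauchy's estimate now gives
$$\frac{|\kappa(S,S,H,\dots,H)|}{m!}\le(18/\rho)^m\sum_{A\in\mathcal A}\alpha_A.$$
Each member of $\mathcal A$ is within distance 3 of at most $mD^3\cdot2(eD^3)^{m-1}\le(2eD^3)^m$ members, itself included. Greedy colouring splits $\mathcal A$ into at most that many classes, and (4) applies to each class. This completes the proof. ∎

For a centered $b$-bounded additive functional $S$, the lemma gives $|\kappa_{m+2}(S)|\le m!(CD^4b)^m\sigma(S)^2$. Summing the cumulant series gives $\log Ee^{tS}\le t^2\sigma(S)^2$ for $|t|\le1/(2CD^4b)$. Consequently
$$\|S\|_p\le C\big(\sqrt p\,\sigma(S)+pD^4b\big),\qquad p\ge2.\tag{5}$$

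## 4. A cumulant expansion

In Sections 4–6, $W=\sum X_i$ takes values in $\mathbb R^N$. We write $\Sigma$ for its covariance matrix and $\kappa_m$ for its $m$th cumulant tensor. The notation $\kappa_{m+1}\cdot T$ means that the last $m$ indices of $\kappa_{m+1}$ are contracted with the first $m$ indices of $T$.

**Lemma 6.** Suppose $|X_j|\le\delta$ for all $j$.

(a) If $\psi$ is a bounded vector-valued function of one $X_i$, then, with $m\ge1$ copies of $W$,
$$|\kappa(\psi,W,\dots,W)|\le m!\,(CD\delta)^mE|\psi|.$$

(b) Let $M\ge2$, and let $g$ be smooth with values in a Euclidean space. Put $Q=\sum_j|X_j|^M$ and $g^*(x)=\sup_{|h|\le3DM\delta}|\nabla^Mg(x+h)|$. Then
$$\Big|E[W\otimes g(W)]-\sum_{m=0}^{M-1}\frac{\kappa_{m+1}\cdot E\nabla^mg(W)}{m!}\Big|\le\delta\,(CD^2)^M\,E[(Q+EQ)g^*(W)].$$

*Proof.* Write $W_U=\sum_{j\in U}X_j$ and $\Delta_xg=g(\cdot+x)-g$. We expand $E[\psi\otimes g(W)]$ into terms
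$$\pm E[\psi\otimes\Delta_{x_1}\cdots\Delta_{x_\ell}g(W_U)].$$
Each $x_l$ is a copy of some $X_j$. Each of the factors $\psi,x_1,\dots,x_\ell$ is either *active*, meaning taken from the original family, or *frozen*, meaning taken from an independent copy of the family. Let $A$ be the set of vertices of the active factors.

Start with $\ell=0$, $A=\{i\}$ and $U=[n]$. Stop when $\ell=M$, or when $A=\emptyset$ and $U=[n]$. Otherwise exactly one of the following rules applies.

1. If $\bar A\cap U\neq\emptyset$, let $j$ be its least element and substitute
$$g(W_U)=g(W_{U\setminus\{j\}})+\Delta_{X_j}g(W_{U\setminus\{j\}}).$$
2. If $A\ne\emptyset$ and $\bar A\cap U=\emptyset$, the active factors are independent of $W_U$. Freeze them jointly, using one fresh copy of the family.
3. If $A=\emptyset$ and $U\ne[n]$, let $j$ be the least vertex outside $U$ and substitute
$$g(W_U)=g(W_{U\cup\{j\}})-\Delta_{X_j}g(W_U).$$

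*Counting the terms.* Consider a branch with $\ell$ differences. Between two freezings, rule 1 removes distinct vertices from the closed neighbourhood of the active vertices. So rule 1 is used at most $D(\ell+1)$ times in all. Each use of rule 3 either restores a removed vertex or creates a difference. The branch therefore has at most $2D(\ell+1)+\ell$ binary splittings, and the procedure terminates.

A terminal term is determined by the splittings at which a difference was chosen. There is one terminal term with $\ell=0$, namely $E\psi\otimes Eg(W)$. For $\ell\ge1$ there are at most $\binom{5D\ell}{\ell}\le(5eD)^\ell$.

Each new factor's vertex is equal or adjacent to that of an earlier factor. So all these vertices lie in the ball $B(i,M)$.

*Estimating the terms.* Put $x_*=\max_l|x_l|$, and use
$$\Delta_{x_1}\cdots\Delta_{x_\ell}g(w)=\int_{[0,1]^\ell}\nabla^\ell g\Big(w+\sum_l t_lx_l\Big)[x_1,\dots,x_\ell]\,dt.$$
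If $\ell=M$, then $|W-W_U|\le2DM\delta$, so the term has norm at most $E[|\psi|x_*^Mg^*(W)]$.

If $1\le\ell<M$, then $U=[n]$ and the factors are independent of $W$. Expand the integrand about $W$ up to total degree $M-1$, noting that $\ell^{m-\ell}/(m-\ell)!\le e^\ell$. The part of degree $m\ge\ell$ is the contraction of $E\nabla^mg(W)$ with a deterministic tensor of norm at most $e^\ell\delta^mE|\psi|$. The remainder is at most $e^\ell E[|\psi|x_*^Mg^*(W)]$.

Altogether,
$$E[\psi\otimes g(W)]=\sum_{m<M}c_m\cdot E\nabla^mg(W)+R_i,\qquad|c_m|\le(CD\delta)^mE|\psi|.$$
The tensors $c_m$ do not depend on $g$, and we may symmetrize them in their last $m$ indices. For $g(x)=e^{\langle\theta,x\rangle}$ we have $R_i=O(|\theta|^M)$. Dividing by $Eg(W)$ and comparing Taylor coefficients shows that $c_m=\kappa(\psi,W,\dots,W)/m!$. This proves (a).

For (b), take $\psi=X_i$ and use $x_*^M\le\sum_l|x_l|^M$. Since frozen factors are independent of $W$,
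$$|R_i|\le\delta(CD)^M\sum_{j\in B(i,M)}E\big[(|X_j|^M+E|X_j|^M)g^*(W)\big].$$
Sum over $i$. Each $j$ lies in at most $D^M$ of the balls. ∎

## 5. The score estimate

Set $K=C_0D^4$, where $C_0$ is a sufficiently large absolute constant, and put $\Gamma=I+\Sigma$.

**Proposition 7.** Let $p\ge3$ be an integer. Let the $X_i$ be centered, with
$$|X_i|\le\delta,\qquad\sum_iE|X_i|^p\le\delta^p,\qquad\delta\le(40Kp^{3/2})^{-1}.$$
Let $\gamma\sim N(0,I)$ be independent of $W$. Then for all $v\in\mathbb R^N$,
$$\big\|E[\langle v,W-\Sigma\gamma\rangle\mid W+\gamma]\big\|_p\le CKp\,\delta\,|\Gamma^{1/2}v|.$$

*Proof.* Let $p'=p/(p-1)$. Let $f$ be bounded and measurable with $\|f(W+\gamma)\|_{p'}\le1$. Define
$$g(x)=Ef(x+\gamma),\qquad T_k=E\nabla^kg(W),$$
$$e_k=\big|\Gamma^{-1/2}\big(E[W\otimes\nabla^kg(W)]-\Sigma T_{k+1}\big)\big|.$$
Gaussian integration by parts gives
$$E[\langle v,W-\Sigma\gamma\rangle f(W+\gamma)]=\langle v,E[Wg(W)]-\Sigma T_1\rangle.$$
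By duality it suffices to prove $e_0\le CKp\delta$. We bound each $e_k$ in terms of later ones.

*Step 1: derivatives of $g$.* Put $\Phi(x)=\|f(x+\gamma)\|_{p'}$, so that $\|\Phi(W)\|_{p'}\le1$. We have $\nabla^kg(x)=E[f(x+\gamma)\mathrm{He}_k(\gamma)]$, where $\mathrm{He}_k$ is the Hermite tensor. Gaussian hypercontractivity gives $\|\langle A,\mathrm{He}_k(\gamma)\rangle\|_p\le p^{k/2}\sqrt{k!}\,|A|$ for every tensor $A$. Hence
$$|\nabla^kg(x)|\le p^{k/2}\sqrt{k!}\,\Phi(x).$$
The function $g$ is entire, and $(k+j)!\le2^{k+j}k!j!$. So
$$|\nabla^kg(x+h)|\le(2p)^{k/2}\sqrt{k!}\,\Phi(x)\sum_{j\ge0}\frac{(\sqrt{2p}\,|h|)^j}{\sqrt{j!}}.$$
If $|h|\le3Dp\delta$, then $\sqrt{2p}\,|h|\le1/2$. Therefore
$$\Big\|\sup_{|h|\le3Dp\delta}|\nabla^kg(W+h)|\Big\|_{p'}\le b_k:=2(2p)^{k/2}\sqrt{k!}.\tag{6}$$
In particular, $|T_k|\le b_k$.

*Step 2: weighted derivatives.* By (5), $\|\langle a,\Gamma^{-1/2}W\rangle\|_p\le C\sqrt p\,|a|$ for every vector $a$. For any family of vectors $(a_\beta)$, Minkowski's inequality then gives
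$$\Big\|\Big(\sum_\beta\langle a_\beta,\Gamma^{-1/2}W\rangle^2\Big)^{1/2}\Big\|_p\le C\sqrt p\Big(\sum_\beta|a_\beta|^2\Big)^{1/2}.$$
By duality, Hölder's inequality and (6),
$$|\Gamma^{-1/2}E[W\otimes\nabla^kg(W)]|\le C\sqrt p\,b_k\le Cb_{k+1}.$$
It follows that
$$|\Gamma^{1/2}T_{k+1}|\le e_k+Cb_{k+1},\qquad e_k\le(C+\|\Sigma\|_{\rm op})\,b_{k+1}.\tag{7}$$

*Step 3: contractions.* We claim that for $j\ge1$, $0<\eta\le1$, and every tensor $T$ of order at least $j+1$,
$$\frac{|\Gamma^{-1/2}\kappa_{j+2}\cdot T|}{(j+1)!}\le(K\delta)^j\big(\eta\,|\Gamma^{1/2}T|+\eta^{-p}|T|\big).\tag{8}$$
It suffices to treat $T$ of order $j+1$, since one can then take the $\ell^2$ norm over the remaining indices.

Split the third argument of the cumulant as $W=W^{\le}+W^{>}$, where $W^\le=\sum_i X_i1_{\{|X_i|\le\eta\delta\}}$. We have
$$\sum_iE|X_i|1_{\{|X_i|>\eta\delta\}}\le\eta^{1-p}\delta.$$
By Lemma 6(a), the contribution of $W^>$ is bounded by the second term in (8).

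For $W^\le$ we use an identity from the proof of the little Grothendieck inequality:
$$x=E[\gamma\,h(\gamma,x)],\qquad h(\gamma,x)=\sqrt{\pi/2}\,|x|\operatorname{sgn}\langle\gamma,x\rangle.$$
Take independent standard Gaussian vectors $\gamma_1,\dots,\gamma_j$, and put
$$H_1=\sum_ih(\gamma_1,X_i)1_{\{|X_i|\le\eta\delta\}},\qquad H_l=\sum_ih(\gamma_l,X_i)\quad(2\le l\le j).$$
Let $\tau=T[\,\cdot\,,\gamma_1,\dots,\gamma_j]\in\mathbb R^N$. By multilinearity, the contribution of $W^\le$ to $\langle v,\kappa_{j+2}\cdot T\rangle$ equals
$$E_{\gamma_1,\dots,\gamma_j}\,\kappa\big(\langle v,W\rangle,\langle\tau,W\rangle,H_1,\dots,H_j\big),$$
where the cumulant is computed with the $\gamma_l$ fixed. By Lemma 5 its absolute value is at most
$$j!\,(K\delta)^j\eta\,|\Sigma^{1/2}v|\,E|\Sigma^{1/2}\tau|.$$
Since $E|\Sigma^{1/2}\tau|^2=|\Sigma^{1/2}T|^2$ and $\Sigma\preceq\Gamma$, this proves (8).

*Step 4: closing the recursion.* Apply Lemma 6(b) to $\nabla^kg$ with $M=p$. By (R), $\|Q\|_p\le CDp\,\delta^p$. By Hölder's inequality and (6), the remainder is at most $(K\delta)^{p-1}b_{k+p}$.

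The term $m=0$ vanishes, and the term $m=1$ is $\Sigma T_{k+1}$. Bound the other terms by (8) with $\eta=e^{-k/p}$, and then use (7). This gives
$$e_k\le\sum_{j=1}^{p-1}(K\delta)^j\big(e^{-k/p}e_{k+j}+Ce^kb_{k+j+1}\big).$$
Let $\Lambda=\sup_{k\ge0}e_k/(e^{2k}b_{k+1})$, which is finite by (7). Since $e^k\le e^{2k}e^{-k/p}$,
$$e_k\le(\Lambda+C)\,e^{2k}\sum_{j=1}^{p-1}(e^2K\delta)^je^{-k/p}b_{k+j+1}.\tag{9}$$
For $j\le p-1$, the inequality $k+p\le p^2e^{k/p^2}$ gives
$$\frac{b_{k+j+1}}{b_{k+1}}\le(2p(k+p))^{j/2}\le(2p^3)^{j/2}e^{k/p}.$$
Also $\sqrt2\,e^2K\delta p^{3/2}\le1/3$. So (9) implies $\Lambda\le(\Lambda+C)/2$, that is, $\Lambda\le C$.

Finally, take $k=0$ in (9). We have $b_2\le Cp$ and $b_{j+1}\le b_2(2p^2)^{(j-1)/2}$ for $j\le p-1$. Summing the geometric series gives $e_0\le CKp\delta$. ∎

## 6. Proof of Theorem 4

Scale so that $b=1$. Let $B$ be a standard Brownian motion in $\mathbb R^N$, independent of $(X_i)$, and put
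$$y_s=sW+B_s,\qquad m_s=E[W\mid y_t,\ t\le s].$$
By Bayes' formula, $m_s=E[W\mid y_s]$. By Lévy's characterization, the innovation process $\tilde B_s=y_s-\int_0^sm_t\,dt$ is a standard Brownian motion.

Let $P_s=\Sigma(I+s\Sigma)^{-1}$. Then $P_s'=-P_s^2$ and $\int_s^\infty P_t^2\,dt=P_s$. Hence
$$G=\int_0^\infty P_s\,d\tilde B_s\sim N(0,\Sigma).$$
We have $d(P_sy_s)=P_s(m_s-P_sy_s)\,ds+P_s\,d\tilde B_s$. With $s_0=(40Kp^{3/2})^{-2}$, this gives
$$W-G=(W-P_{s_0}y_{s_0})-\int_{s_0}^\infty P_s\,d\tilde B_s+\int_0^{s_0}P_s(m_s-P_sy_s)\,ds.\tag{10}$$
Note also that
$$W-P_sy_s=(I+s\Sigma)^{-1}(W-\Sigma B_s).\tag{11}$$

Fix a unit vector $u$. By (11), the first two terms of (10), paired with $u$, consist of a centered 1-bounded additive functional and two centered Gaussian variables. Each of the three has variance at most $1/s_0$. By (5), their total $L^p$ norm is at most
$$C\big(\sqrt{p/s_0}+pD^4\big)\le CKp^2.$$

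For $s\le s_0$, set $W'=\sqrt s\,W$, $\Sigma'=s\Sigma$ and $\gamma=B_s/\sqrt s$. Taking conditional expectations in (11),
$$\langle u,P_s(m_s-P_sy_s)\rangle=s^{-3/2}E[\langle v,W'-\Sigma'\gamma\rangle\mid W'+\gamma],\qquad v=\Sigma'(I+\Sigma')^{-2}u.$$
With $\sigma=|\Sigma^{1/2}u|$, we have $|(I+\Sigma')^{1/2}v|\le\min(1,\sqrt s\,\sigma)$. Apply Proposition 7 to the vectors $\sqrt s\,X_i$, with $\delta=\sqrt s$. The last term of (10) then contributes at most
$$CKp\int_0^{s_0}\min(1,\sqrt s\,\sigma)\,\frac{ds}s\le CKp\big(1+\log_+(\sqrt{s_0}\,\sigma)\big).$$
Since $\sqrt{s_0}\le1/D$, the theorem follows. ∎

## 7. Proof of Theorem 1

*Step 1: reduction to a finite grid.* The variance bound in Section 2 gives
$$E|Y(t)-Y(s)|^2\le\sum_{a=1}^r|F_a(t_a)-F_a(s_a)|,\qquad F_a(x)=D\sum_iE\big[V_i\,|\nu_i|\{y:y_a\le x\}\big].\tag{12}$$
The $F_a$ are bounded and right-continuous. By Dudley's theorem, $G$ has a version that is a uniformly continuous function of $(F_a(t_a))_{a\le r}$. Thus both $Y$ and $G$ are continuous from above, and it suffices to couple them on $\mathbb Q^r$.

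It is in fact enough to couple them on finite product grids. Take grids increasing to $\mathbb Q^r$, and extend each coupling to $\mathbb Q^r$ using conditional laws. These couplings have fixed marginals, so they are tight in the product topology. Any weak limit satisfies the bound, by lower semicontinuity and monotone convergence.

Given a finite product grid, move the mass of $\nu_i$ by rounding each coordinate up to the grid, and discard mass beyond the grid. This preserves $Y$ on the grid and does not increase $V_i$. We may therefore assume that the $\nu_i$ live on $\{1,\dots,m\}^r$ and that $t\in\{0,\dots,m\}^r$. By scaling, assume $\sum_iEV_i^q\le1$.

*Step 2: size classes.* Choose $L\ge1$ with $n2^{-L}\le1$. For $1\le k\le L$, put
$$\beta_k=2^{1-k},\qquad\Omega_{ik}=\{2^{-k}<V_i\le\beta_k\},\qquad n_k=\sum_iP(\Omega_{ik}).$$
Then
$$\sum_{k=1}^L2^{-kq}n_k\le1.\tag{13}$$
Let $\Omega_{i0}$ be the complement of $\bigcup_{k\ge1}\Omega_{ik}$. Let $Y_k$ be the centered process built from the measures $\nu_{ik}=\nu_i1_{\Omega_{ik}}$, so that $Y=\sum_{k=0}^LY_k$.

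Let $(G_k)_{k=0}^L$ be centered and jointly Gaussian, with the same covariance as $(Y_k)_{k=0}^L$. We will couple these two families and take $G=\sum G_k$. The bound (12) holds for $Y_k$ and $G_k$ with $\nu_{ik}$ in place of $\nu_i$.

Class 0 needs no coupling. For $s\in\{1,2,q\}$ we have $\sum_iEV_i^s1_{\Omega_{i0}}\le2$. So (R) and (G) give
$$\big\|\max|Y_0|\big\|_q+\big\|\max|G_0|\big\|_q\le C_r\sqrt d\,Dq.\tag{14}$$

*Step 3: a coarse grid for each class.* Fix $k\ge1$. The measure $\mu_k=\sum_iE|\nu_{ik}|$ has mass at most $\beta_k2^{kq}$. On each axis $a$, choose cut points $0=x_0<\dots<x_M=m$ greedily so that:

* each open slab $\{x_{l-1}<y_a<x_l\}$ has $\mu_k$-mass at most $\beta_k$;
* each slab $\{x_{l-1}<y_a\le x_l\}$ with $l<M$ has mass greater than $\beta_k$.

Then $M\le2^{kq}+1$. The product $\mathcal T_k$ of the sets of cut points has at most $2^{r(kq+1)}$ elements.

Set $h_k=\lceil kq\rceil+2\le3kq$. On each axis, group the intervals $(x_{l-1},x_l]$ into consecutive blocks of $2^j$ intervals, for $0\le j<h_k$. Products of these blocks form $h_k^r$ partitions of $\{1,\dots,m\}^r$ into boxes. Define
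$$\Psi_k\nu=h_k^{-r/2}(\nu(I))_I,$$
where $I$ runs over the boxes of all these partitions. Then $|\Psi_k\nu|$ is at most the total variation of $\nu$. By binary expansion, every orthant $(-\infty,t]$ with $t\in\mathcal T_k$ meets $\{1,\dots,m\}^r$ in a disjoint union of at most $h_k^r$ boxes.

*Step 4: one coupling for all classes.* Let $p=\lceil4rq\rceil$, and put
$$U_i=(2^{k/2}\Psi_k\nu_{ik})_{k=1}^L,\qquad X_i=U_i-EU_i.$$
On $\Omega_{ik}$ with $k\ge1$ we have $|U_i|\le2^{1-k/2}$, and $U_i=0$ on $\Omega_{i0}$. By (13), $\sum E|U_i|^p\le2^p$. So Theorem 4 applies to $W=\sum X_i$ with $b=4$.

The vector $W$ is a linear function of $(Y_k)_k$. By sampling from the conditional law, realize $(G_k)_k$ so that the same linear function of it equals the Gaussian vector supplied by Theorem 4.

For $t\in\mathcal T_k$, each coordinate of $Y_k(t)$ has the form $c\langle u,W\rangle$. Here $0\le c\le2^{-k/2}h_k^r$, and $u$ is a unit vector supported on the $k$th block. Moreover,
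$$E\langle u,W\rangle^2\le4Dn_k\le4D\,2^{kq}.$$
Theorem 4 therefore gives
$$\|Y_k(t)-G_k(t)\|_p\le C_r\sqrt d\,D^4q^{r+2}k^{r+1}2^{-k/2},\qquad t\in\mathcal T_k.\tag{15}$$

*Step 5: oscillations.* For $t\in\mathcal T_k$, let $I_t$ be the set of points that round down, coordinatewise, to $t$. For $s\in I_t$, the set $(-\infty,s]\setminus(-\infty,t]$ lies in a union $O_t$ of at most $r$ open slabs, which depends only on $t$. Hence
$$\max_{s\in I_t}|Y_k(s)-Y_k(t)|\le\sum_i|\nu_{ik}|(O_t)+r\beta_k.$$
The summands lie in $[0,\beta_k]$ and have total mean at most $r\beta_k$. By (R), the left side has $L^p$ norm at most $C_rDp\beta_k$.

On $I_t$, each function $F_a$ for class $k$ varies by at most $D\beta_k^2$. By (G), the oscillation of $G_k$ on $I_t$ has $L^p$ norm at most $C_r\sqrt{dDp}\,\beta_k$.

Thus the bound (15) also holds for $\max_{s\in I_t}|Y_k(s)-G_k(s)|$, with a larger $C_r$. Taking the maximum over $t\in\mathcal T_k$ costs a factor $|\mathcal T_k|^{1/p}\le2^{1+k/4}$. So
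$$\Big\|\max_s|Y_k(s)-G_k(s)|\Big\|_p\le C_r\sqrt d\,D^4q^{r+2}k^{r+1}2^{-k/4}.$$
Sum over $k\ge1$, use $p\ge q$, and add (14). ∎

## 8. Brownian approximation

We return to the notation of Section 1.1. Let $Z_n^{(k)}(t)=Z^{(k)}(\lfloor\lambda_kt\rfloor/\lambda_k)$, and let $\zeta_{ik}$ be its jump at $i/\lambda_k$. By (3),
$$E\zeta_{ik}\zeta_{jl}=1_{\{i=j\}}\frac{\Sigma_{kl}}{\sqrt{\lambda_k\lambda_l}}.$$
Put $R=Z-Z_n$. The reflection principle and a union bound give
$$E\sup_t|R(t)|^2\le C\sum_k\Sigma_{kk}\frac{\log2\lambda_k}{\lambda_k}.\tag{16}$$

**Proof of Corollary 2.** Replacing each $J_{ik}$ by $1_{[i/\lambda_k,1]}$ costs at most $\epsilon_7$. Next apply Theorem 1 with
$$\nu_i=\sum_{k:\,i\le\lambda_k}X_{ik}\mathbf e_k\,\delta_{i/\lambda_k},$$
where $\mathbf e_k$ is the $k$th basis vector. This replaces $(X_{ik})_{i\le\lambda_k}$ by a Gaussian array $\xi$ with the same covariance, and accounts for the first term of the bound.

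Let $H=\operatorname{Cov}\xi-\operatorname{Cov}\zeta$, and let $\Delta$ be the diagonal matrix of the absolute row sums of $H$. Then
$$\Delta\pm H\succeq0,\qquad\operatorname{tr}\Delta\le2(\epsilon_4+\epsilon_5).$$
Take $z\sim N(0,\Delta-H)$ independent of $\xi$, and $z'\sim N(0,\Delta)$ independent of $\zeta$. Then $\xi+z$ and $\zeta+z'$ have the same law, so there is a coupling with $\xi-\zeta=z'-z$.

Both $z$ and $z'$ have covariance at most $2\Delta$. By (G), their partial sum processes have expected supremum at most $C\sqrt{d\operatorname{tr}\Delta}$. Finally, $E\sup|R|\le C\epsilon_6$ by (16). Gluing these couplings proves the corollary. ∎

**Proof of Proposition 3.** In [14], $\epsilon_6$ enters only as the bound on $|Eg(Z)-Eg(Z_n)|$. Both processes take values in a common separable subspace for the uniform norm. Interpolate between independent copies by $\sqrt s\,Z+\sqrt{1-s}\,Z_n$ and use Gaussian integration by parts. This gives
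$$|Eg(Z)-Eg(Z_n)|\le\frac12\|g\|_{M^1}\sup_{\mathcal B}\big|E\mathcal B[Z,Z]-E\mathcal B[Z_n,Z_n]\big|,$$
where $\mathcal B$ ranges over deterministic symmetric bilinear forms of norm at most 1.

The difference on the right equals $E\mathcal B[R,R]+2E\mathcal B[Z_n,R]$. The first term is bounded by (16). For the second, put
$$\varphi_{ik}(t)=(\lambda_kt-i+1)\,1_{[(i-1)/\lambda_k,\,i/\lambda_k)}(t).$$
By (3), $E[\zeta_{ik}R]=\lambda_k^{-1}\sum_l\Sigma_{kl}\mathbf e_l\varphi_{ik}$. Hence
$$E\mathcal B[Z_n,R]=\sum_{k,l}\frac{\Sigma_{kl}}{\lambda_k}\sum_{i\le\lambda_k}\mathcal B\big[\mathbf e_k1_{[i/\lambda_k,1]},\mathbf e_l\varphi_{ik}\big].\tag{17}$$

Fix $k,l$. Group the cells $[j/\lambda_k,(j+1)/\lambda_k)\cap[0,1]$, for $1\le j\le\lambda_k$, into dyadic blocks counted from the right. There are at most $\log_2(2\lambda_k)$ block sizes. Each interval $[i/\lambda_k,1]$ is a disjoint union of blocks, with at most one of each size.

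Blocks of one size contribute $\sum_I\mathcal B[\mathbf e_k1_I,\mathbf e_l\varphi_I]$ to the inner sum in (17). Here $\varphi_I$ is the sum of those $\varphi_{ik}$ for which $[i/\lambda_k,1]$ uses $I$. With independent random signs $\varepsilon_I$, this contribution equals
$$E\,\mathcal B\Big[\mathbf e_k\sum_I\varepsilon_I1_I,\ \mathbf e_l\sum_I\varepsilon_I\varphi_I\Big].$$
Each of the two sums has disjointly supported terms bounded by 1, so the contribution is at most 1 in absolute value. The inner sum in (17) is therefore at most $\log_2(2\lambda_k)$ in absolute value, which proves the proposition. ∎
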